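\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\obj}{\mathtt{Obj}}
\newcommand{\opt}{\mathtt{OPT}}
\newcommand{\ed}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\lcs}{lcs}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rad}{Rad}

\title{Dimension-Free Sampling for Medians under the Ulam Metric,\\
and an Approximation Scheme for Strings of Bounded Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The median string problem asks for a string of minimum total edit distance
(here, insertions and deletions) to $m$ given strings of length at most $n$.
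We study inputs in which each symbol occurs at most $t$ times per string.
The case $t=1$ contains the Ulam metric.

Our main result is that a uniform sample whose size depends only on $t$ and
$\eps$ preserves the objective value of every string within a factor
$1\pm\eps$, up to a common additive shift. The size is independent of $n$, $m$
and the alphabet, although the Ulam metric has neither constant-size sketches
nor a constant-distortion embedding into $\ell_1$.

We deduce an approximation scheme for the median of such strings, a problem
that is NP-hard already for $t=1$. For fixed $t$ and $\eps$ it reads $O(1)$
input strings and runs in expected time $\tilde O(n)$. We also obtain
$k$-median coresets of size independent of $n$ and $m$. Finally, when the median
must be a permutation, we reduce the problem with any number of inputs to the
problem with a constant number, losing only $\eps$ in the approximation factor.
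\end{abstract}

\section{Introduction}

A median summarizes a data set by a single point. Given a finite multiset $S$ in
a metric space with distance $\ed$, it is a point $y$ of the space minimizing
\[
  \obj(S,y):=\frac1{|S|}\sum_{x\in S}\ed(x,y).
\]
In every metric, the best point of $S$ is a $2$-approximate median. In $\ell_1$
and $\ell_2$ much more is true: a uniform sample of constant size suffices to
compare all candidate medians within a factor $1+\eps$, whatever the dimension
(see~\cite{CK25,CKP26,CK26}). Such sampling theorems underlie approximation
schemes, coresets and streaming algorithms.

For strings under edit distance this is the \emph{median string} problem.
Throughout, edit distance counts insertions and deletions, so that
$\ed(x,y)=|x|+|y|-2\lcs(x,y)$. Dynamic programming solves the problem for $m$
strings of length $n$ in time $n^{O(m)}$~\cite{San75}. The difficulty therefore
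lies in the number of strings, and a constant-size sample would remove it.

Work on beating the factor $2$ has concentrated on the \emph{Ulam metric}, which
is $\ed/2$ restricted to the permutations of $[n]$. Chakraborty, Das and
Krauthgamer~\cite{CDK21} gave the first $(2-\delta)$-approximation for the Ulam
median, as well as a $3/2$-approximation for constant $m$. The factor for
general $m$ was improved to $1.999$~\cite{CDK23} and then to
$1.968$~\cite{CDN26}. Both improvements build a candidate from a constant number
of inputs. The problem is NP-hard~\cite{FGHK25}, even to approximate within
$35/34-\eps$ for four permutations~\cite{ACC26}. Extending the algorithms to
edit distance, even on restricted inputs, was posed as a problem
in~\cite{CDK23}; the extension in~\cite{CDK21} prescribes the length of the
median and needs a large optimum.

We show that constantly many inputs determine the median to \emph{any} accuracy.
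Call a string \emph{$t$-bounded} if no symbol occurs in it more than $t$ times.
Permutations and partial rankings are $1$-bounded. Our main result is the
following (see Section~\ref{sec:sampling}).

\begin{theorem}\label{thm:sample}
For every $t\ge1$ and $\eps\in(0,1)$ there is $M_0=M_0(t,\eps)$ with the
following property. Let $S$ be a multiset of $t$-bounded strings, and let $T$
consist of $M\ge M_0$ independent uniform samples from $S$. With probability at
least $1-\eps$ there is a real number $b$ such that for every string $y$,
\[
  (1-\eps)\obj(S,y)\le\obj(T,y)-b\le(1+\eps)\obj(S,y).
\]
\end{theorem}

Nothing is assumed about the lengths, the alphabet or the optimal value, and $y$
need not be $t$-bounded. The shift $b$ is needed because a uniform sample can
miss distant outliers, and it does not affect which $y$ is best. The guarantee
is of the kind that Carmel and Krauthgamer call a stable coreset~\cite{CK25}.
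It cannot be imported from $\ell_1$: embeddings of the Ulam metric into
$\ell_1$, and constant-size sketches of it, lose a factor
$\Omega(\log n/\log\log n)$~\cite{AK10}.

The first consequence is an approximation scheme (see Section~\ref{sec:scheme}).
We know of no previously published factor $2-\Omega(1)$ for this class of
inputs.

\begin{theorem}\label{thm:scheme}
Fix $t$ and $\eps$. There is a randomized algorithm that, given $t$-bounded
strings of length at most $n$, reads $O(1)$ of them, runs in expected time
$n(\log n)^{O(1)}$, and returns a $(1+\eps)$-approximate median string with
probability at least $1-\eps$. The same factor is achievable deterministically
in polynomial time. Computing an exact median is NP-hard already for $t=1$.
\end{theorem}

For $t=1$ the output can be taken to be $1$-bounded. Thus the median problem for
the Ulam metric on partial rankings has an approximation scheme, and the
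inapproximability in~\cite{ACC26} is caused by the requirement that the output
rank every symbol. Theorem~\ref{thm:sample} applies under that requirement too,
and shows that a bounded number of inputs is essentially the hardest case (see
Section~\ref{sec:perm}).

\begin{theorem}\label{thm:perm}
Suppose that for every fixed number of input permutations (with repetitions
allowed), the Ulam median has a polynomial-time $\alpha$-approximation. Then for
every $\eps>0$ it has a polynomial-time $(\alpha+\eps)$-approximation for any
number of inputs. In particular, it has a deterministic polynomial-time
$(3/2+\eps)$-approximation.
\end{theorem}

With non-uniform sampling we can remove the shift and handle several centers
(see Section~\ref{sec:coreset}). Write $\ed(x,C)=\min_{y\in C}\ed(x,y)$.

\begin{theorem}\label{thm:coreset}
Every multiset $S$ of $t$-bounded strings has a subset $T$, of size bounded by a
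function of $k,t,\eps$, and positive weights $w_x$, such that for every nonempty
set $C$ of at most $k$ strings,
\[
  \sum_{x\in T}w_x\,\ed(x,C)\in(1\pm\eps)\sum_{x\in S}\ed(x,C).
\]
\end{theorem}

\begin{remark}
The sample sizes come from a regularity-type iteration. They are computable, but
of tower type in $t/\eps$, and so is the exponent of $\log n$ in
Theorem~\ref{thm:scheme}.
\end{remark}

\subsection{Technical Overview}

\paragraph{Independent strings.}
By symmetrization, it suffices to show that no string $y$, chosen after seeing
random signs $\sigma_1,\dots,\sigma_M$, can make $\sum_i\sigma_i\ed(x_i,y)$
large. For a uniform index $i$, the strings $x_i$ and $y$ are independent. We
prove that for independent strings, $\lcs(x,y)$ is approximately a sum of small
terms, each of which depends on only constantly many bits about $x$ and about
$y$. Such a term cannot correlate with many signs. This follows the spirit of
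the link between VC dimension and communication under product
distributions~\cite{KNR99}. Independence is what lets us avoid the lower bound
of~\cite{AK10}.

\paragraph{The high regime.}
First allow an error proportional to the length. Using a few reference strings,
we cover most of an optimal alignment by constantly many fixed \emph{lanes}. The
$\lcs$ becomes the longest chain in a partial order of bounded width. We approach
this chain by gradient steps, using only fractional solutions of the simple form
above, as in proofs of weak regularity~\cite{FK99,TTV09}. If the current solution
is too large, it overfills many antichains, and we need a simple witness of this.

To build one, we insert a fixed order of the lanes between the orders given by
$x$ and by $y$. Almost every crossing is then caused by one of the two strings
alone, and the witness can be computed by averaging over intervals chosen by that
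string. The intervals may have any of $\log n$ scales. An energy argument,
reminiscent of global correlation rounding~\cite{BRS11}, shows that around a
typical point the averages at all scales lie near one subspace of bounded
dimension.

\paragraph{The general case.}
When all strings are within distance $R$ of a center $z$, the error must be
proportional to $R$. Only $O(R)$ locations of $z$ lie in an interval that is
densely edited on average. Elsewhere the edits of two independent strings rarely
interact, and their costs nearly add. This reduces the problem to strings of
length $O(R)$. Densely edited intervals were used to estimate Ulam distance
in~\cite{AIK09}.

\paragraph{Near-linear time.}
On the sample, the dynamic program remembers one position in each string. We
allow it to remember an old position only if that position has a small random
rank, as in the least-element lists of~\cite{Coh97}. This leaves $\tilde O(n)$
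states and costs a factor $1+\eps$.

\subsection{Conclusion}

For strings of bounded multiplicity, a constant-size sample captures the median
objective. We leave three questions open. Does a sample of size polynomial in
$t/\eps$ suffice? Does Theorem~\ref{thm:sample} hold when substitutions have unit
cost, a case that our proof does not cover? And what is the best factor for the
Ulam median? By Theorem~\ref{thm:perm}, the last question concerns only a fixed
number of permutations.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations.}
We write $[n]=\{1,\dots,n\}$, $a^+=\max(a,0)$ and $\opt(S)=\min_y\obj(S,y)$. An
\emph{alignment} of $x$ and $y$ is a set of position pairs $(a,b)$ with
$x(a)=y(b)$, strictly increasing in both coordinates. Its maximum size is
$\lcs(x,y)$. We have $\ed(xx',yy')\le\ed(x,y)+\ed(x',y')$. Every finite family of
intervals has a subfamily with the same union that covers each point at most
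twice; we call it a \emph{thin subcover}.

\paragraph{Step functions.}
Let $\xi\in\Omega_1$ and $\zeta\in\Omega_2$ be independent random variables with
finite ranges. A function $F:\Omega_1\times\Omega_2\to[0,1]$ is \emph{$K$-step}
if each $\Omega_i$ can be partitioned into at most $K$ parts so that $F$ is
constant on each product of parts. A $[0,1]$-valued function of $s$ such
functions is $K^s$-step. None of our constants depend on $\Omega_1$ or
$\Omega_2$.

\paragraph{Rademacher averages.}
For a class $\mathcal F$ of functions on points $x_1,\dots,x_M$, let
$\Rad(\mathcal F)=\E_\sigma\sup_{f\in\mathcal F}\frac1M\sum_i\sigma_if(x_i)$,
where $\sigma\in\{\pm1\}^M$ is uniform. We use two standard
facts~\cite[Chapter~26]{SB14}. \emph{Symmetrization}: for independent identically
distributed $x_i$,
\[
  \E\sup_{f}\Big(\frac1M\sum_if(x_i)-\E f\Big)\le2\,\E\Rad(\mathcal F),
\]
and the same holds with absolute values inside both suprema. \emph{Contraction}:
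applying a $1$-Lipschitz function $\phi_i$ to each value $f(x_i)$ does not
increase $\Rad$.

\paragraph{Columns.}
A \emph{column} $\gamma$ of strings $x_1,\dots,x_M$ consists of a nonempty
\emph{support} in $[M]$, whose size we denote by $|\gamma|$, and a position
$\gamma_i$ in $x_i$ for each $i$ in the support, all holding the same symbol. A
sequence of columns is \emph{consistent} if the positions it uses in each $x_i$
strictly increase. It spells a string $y$ with
$\sum_i\lcs(x_i,y)\ge\sum_\gamma|\gamma|$. Conversely, optimal alignments of any
$y$ with the $x_i$ give a consistent sequence attaining equality, with one column
for each position of $y$ that is matched at least once. If $M$ is fixed and the
weight of a column depends only on $|\gamma|$, the standard dynamic
program~\cite{San75} finds a heaviest consistent sequence in polynomial time.

\section{Sampling a Constant Number of Inputs}\label{sec:sampling}

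In this section we prove Theorem~\ref{thm:sample}. It will follow from a bound on
Rademacher averages inside a ball.

\begin{proposition}\label{prop:ball}
For all $t$ and $\eta>0$ there is $K$ such that, if $x_1,\dots,x_M$ are
$t$-bounded strings within distance $R$ of a string $z$, then
\[
  \E_\sigma\max_{y:\,\ed(y,z)\le R}\Big|\sum_{i=1}^M\sigma_i\ed(x_i,y)\Big|
  \le R\,(\eta M+K\sqrt M).
\]
\end{proposition}

We first treat an error proportional to the length of the strings, and then
reduce the general case to that one.

\subsection{High regime: error proportional to the length}

\begin{lemma}\label{lem:structure}
For all $t$ and $\eps\in(0,1)$ there is $K$ with the following property. Let
$x=x(\xi)$ and $y=y(\zeta)$ be strings of length at most $N$, where $x$ is always
$t$-bounded. Then some sum $F$ of at most $KN$ functions, each $K$-step,
satisfies $\E|\lcs(x,y)-F|\le\eps N$.
\end{lemma}

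A \emph{lane system} is a set $P$ of points, split into $W$ linearly ordered
\emph{lanes} of $N$ points each. A point $p$ has two \emph{keys} $X_p(\xi)$ and
$Y_p(\zeta)$, and two bits $u_p(\xi)$ and $v_p(\zeta)$. It is \emph{active} if
$w_p:=u_pv_p$ equals $1$. We require that both keys be nondecreasing along each
lane, and strictly increasing along its active points. Order the active points by
letting $p\prec p'$ if $X_p<X_{p'}$ and $Y_p<Y_{p'}$. Let $L=L(\xi,\zeta)$ be the
size of a longest chain in this order.

\begin{claim}\label{clm:lanes}
In the setting of Lemma~\ref{lem:structure}, there is a lane system with
$W=W(t,\eps)$ lanes such that $\E|\lcs(x,y)-L|\le\eps N$.
\end{claim}

\begin{proof}
Fix an optimal alignment $\mathcal A(x,y)$ for each pair of strings. Let
$s=\lceil2/\eps\rceil$ and $\ell=\lceil2st/\eps\rceil$, and draw independent
copies $z_1,\dots,z_s$ of $x$. Given $y$, a position of $y$ that is matched in
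$\mathcal A(x,y)$ with probability $\pi$ is matched there but in no
$\mathcal A(z_j,y)$ with probability $\pi(1-\pi)^s\le1/s$. Fix the $z_j$ so that
the expected number of such positions is at most $N/s$.

For each $x$ and $j$, choose alignments $\Lambda_{j,1},\dots,\Lambda_{j,\ell}$ of
$x$ and $z_j$ greedily, each a largest alignment that contains no previously
chosen pair. There are at most $tN$ pairs with equal symbols, so
$|\Lambda_{j,\ell}|\le tN/\ell$. Hence every alignment of $x$ and $z_j$ has at
most $tN/\ell$ pairs outside $\bigcup_i\Lambda_{j,i}$.

Create a lane $\{(j,i,c):c\in[N]\}$ for each $(j,i)\in[s]\times[\ell]$. For
$p=(j,i,c)$, if $(a,c)\in\Lambda_{j,i}$ for some $a$, set $u_p=1$ and $X_p=a$.
Otherwise set $u_p=0$ and copy $X_p$ from the preceding point of the lane (or set
it to $0$ if there is none). Define $v_p$ and $Y_p$ in the same way from the
pairs $(c,b)\in\mathcal A(z_j,y)$.

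The keys of a chain form an alignment, so $L\le\lcs(x,y)$. Conversely, composing
$\mathcal A(x,y)$ with $\mathcal A(z_j,y)$ gives an alignment of $x$ and $z_j$.
So among the pairs $(a,b)\in\mathcal A(x,y)$ with $b$ matched to $z_j$, all but
$tN/\ell$ are the keys of an active point. Choosing one such point for each pair
gives a chain. The expected loss is at most $N/s+stN/\ell\le\eps N$.
\end{proof}

A \emph{field} is a family $f=(f_p)_{p\in P}$ of functions
$\Omega_1\times\Omega_2\to[0,1]$. It is $K$-step if every $f_p$ is; the
partitions may depend on $p$. Write $f(Q)=\sum_{p\in Q}f_p$ and
$\langle f,g\rangle=\frac1{|P|}\E\sum_pf_pg_p$, and normalize the norms
$\|\cdot\|_1$ and $\|\cdot\|_2$ in the same way. Let $h$ be the indicator field
of a longest chain, so that $h\le w$ and $h(P)=L$.

\begin{lemma}\label{lem:separate}
For all $W$ and $\eps\in(0,1)$ there is $\kappa\in(0,\eps]$, and for every $K$
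there is $K'=K'(W,\eps,K)$, such that the following holds in any system of $W$
lanes. If $f\le w$ is a $K$-step field and $\E(f(P)-L)^+>\eps|P|$, then some
$K'$-step field $g$ satisfies $\langle g,f-h\rangle\ge\kappa$.
\end{lemma}

It is essential that $\kappa$ does not depend on $K$. We postpone the proof and
first show how the lemma is used.

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Apply Claim~\ref{clm:lanes} with accuracy $\eps/2$, and take $\kappa$ from
Lemma~\ref{lem:separate} with accuracy $\eps'=\eps/(6W)$. Start with $f=0$ and
repeat the following step. If $\E f(P)<\E L-\eps'|P|$, let $g\equiv-1$.
Otherwise, if $\E(f(P)-L)^+>\eps'|P|$, take $g$ from Lemma~\ref{lem:separate}. If
neither holds, stop. Replace each $f_p$ by the point of $[0,w_p]$ nearest to
$f_p-\kappa g_p$.

In both cases $\langle g,f-h\rangle\ge\kappa$ and $\|g\|_2\le1$, so
$\|f-\kappa g-h\|_2^2\le\|f-h\|_2^2-\kappa^2$. Clipping does not increase this
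distance, because $h_p\in[0,w_p]$. There are thus at most $\kappa^{-2}$ steps.
Since $w$ is $2$-step, the final $f$ is $K$-step for some $K=K(t,\eps)\ge W$. It
satisfies
\[
  \E|f(P)-L|=2\,\E(f(P)-L)^+-\E(f(P)-L)\le3\eps'|P|=\eps N/2,
\]
and we take $F=f(P)$.
\end{proof}

The proof of Lemma~\ref{lem:separate} needs two tools. The first says that
averaging over intervals chosen by one side approximately preserves step fields.
A \emph{block operator} is a $P\times P$ matrix $B$, depending on $\xi$ alone or
on $\zeta$ alone, of the following form. There is a fixed linear order on $P$,
and for each value of the variable a partition of $P$ into intervals $J$, such
that $0\le B(p,p')\le1/|J|$ for $p,p'\in J$ and all other entries vanish. The
transpose of a block operator is a block operator.

\begin{lemma}\label{lem:block}
For all $K$ and $\delta>0$ there is $K'$ such that, for every block operator $B$
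and $K$-step field $f$, the field $Bf$ is within $\delta$ of a $K'$-step field in
$\|\cdot\|_1$.
\end{lemma}

\begin{proof}
By symmetry assume $B=B(\xi)$. Write
$f_p(\xi,\cdot)=\sum_{k\le K}c_{p,k}(\xi)e_{p,k}$, where $c_{p,k}\in[0,1]$ and
the $e_{p,k}\in L^2(\Omega_2)$ are the indicators of the parts of a partition.
Then $\sum_k\|e_{p,k}\|^2=1$. In this proof, inner products are those of
$L^2(\Omega_2)$. Using the fixed order, identify $P$ with an initial segment of a
dyadic interval of integers, and set $e_{p,k}=0$ outside $P$. Let
$\eta=\delta^2/K$.

We attach an orthonormal system to each dyadic subinterval $I$, from the top
down. The interval $I$ inherits the system of its parent. Then, as long as some
unit vector $e$ orthogonal to the current system satisfies
\begin{equation}\label{eq:energy}
  \sum_{p\in I}\sum_k\langle e_{p,k},e\rangle^2>\eta|I|,
\end{equation}
we add $e$ to the system. Let $n_I$ be the number of vectors added at $I$. The
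vectors added at the intervals containing a given $p$ are orthonormal. Summing
\eqref{eq:energy} over all added vectors and using Bessel's inequality gives
$\eta\sum_In_I|I|\le|P|$.

Let $3I$ denote $I$ extended by $|I|$ on each side, and let $H_p$ be the span of
the vectors added at all $I$ with $p\in3I$. Then $\sum_p\dim H_p\le3|P|/\eta$, so
all but $\delta|P|$ points have $\dim H_p\le3/(\eta\delta)$.

Fix $p$ and $\xi$, and let $J$ be the block containing $p$. Cover $J$ by at most
two dyadic intervals $I$ that meet it and have $|J|\le|I|<2|J|$. For each of
them, and for each of their ancestors, $p$ lies in the extended interval. So
$H_p$ contains their whole systems, and a unit vector $e\perp H_p$ violates
\eqref{eq:energy} for both. By Cauchy--Schwarz,
\[
  |\langle(Bf)_p(\xi,\cdot),e\rangle|
  \le\frac1{|J|}\sum_{p'\in J}\sum_k|\langle e_{p',k},e\rangle|
  \le\frac{\sqrt{K|J|}\sqrt{4\eta|J|}}{|J|}=2\delta .
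\]
Thus $(Bf)_p(\xi,\cdot)$ is within $2\delta$ of the unit ball of $H_p$, for every
$\xi$.

If $\dim H_p\le3/(\eta\delta)$, cut this ball into boundedly many pieces of
diameter $\delta$. This splits $\Omega_1$ into boundedly many classes, within
each of which the functions $(Bf)_p(\xi,\cdot)$ differ by at most $5\delta$ in
$L^2$. Replace each function by a representative of its class, rounded down to
multiples of $\delta$. The common refinement of the level sets of these
representatives has boundedly many parts, so the result is $K'$-step with
$K'=K'(K,\delta)$. Use the zero function at the other points. The total error is
at most $7\delta$, and we rescale $\delta$.
\end{proof}

The second tool describes incomparable pairs by block operators. For points in
different lanes, active or not, write $p\to p'$ if $X_p\le X_{p'}$ and
$Y_p\ge Y_{p'}$. A \emph{link} from lane $j$ to lane $j'$ is a matrix
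$A=A(\xi,\zeta)$ with three properties.
\begin{enumerate}
\item[(L1)] $A(p,p')=\Gamma_pB(p,p')$, where $B$ is a block operator and $\Gamma$
  is a $\{0,1\}$-valued $2$-step field.
\item[(L2)] If $A(p,p')>0$, then $p$ is in lane $j$, $p'$ is in lane $j'$, and
  $p\to p'$.
\item[(L3)] For every $(\xi,\zeta)$, if the positive entries of $A$ include a
  perfect matching from $U$ to $V$, then
  $\sum_{p\in U,\,p'\in V}A(p,p')\ge|U|^2/(2|P|)$.
\end{enumerate}
By (L1), all row and column sums of $A$ are at most $1$. Hence $A$ and $A^\top$
map fields to fields and do not increase distances in $\|\cdot\|_1$. Given a
family of links, call $p$ \emph{exceptional} at $(\xi,\zeta)$ if some pair
$p\to p'$ has a zero entry in all of them.

\begin{lemma}\label{lem:links}
For every integer $s\ge1$ there is a family of at most $6sW^2$ links for which
the expected number of exceptional points is at most $W|P|/s$.
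\end{lemma}

\begin{proof}
Fix an ordered pair of distinct lanes $(j,j')$. A \emph{merge} is a linear order
on their union that extends the order of each. Let $q_X(\xi)$ be the merge sorted
by $X$, with ties putting lane $j$ first. Let $q_Y(\zeta)$ be the merge sorted by
$Y$, with ties putting lane $j'$ first. For $p$ in lane $j$, let $\rk_q(p)$ be
the number of points of lane $j'$ before $p$ in $q$. If $p'$ is the $c$-th point
of lane $j'$, then
\begin{equation}\label{eq:rank}
  p\to p'\quad\Longleftrightarrow\quad\rk_{q_X}(p)<c\le\rk_{q_Y}(p).
\end{equation}

\emph{Reference merges.}
For a fixed merge $q$, let $\Gamma^q_p$ be the indicator of
$\rk_{q_X}(p)\le\rk_q(p)\le\rk_{q_Y}(p)$, and let it be $0$ outside lane $j$.
This field is $2$-step. Draw independent copies $q_1,\dots,q_s$ of $q_X$. Suppose
that $\rk_{q_X}(p)\le\rk_{q_Y}(p)$ and all $\Gamma_p^{q_i}$ vanish. Then among
the $s+1$ merges $q_X,q_1,\dots,q_s$, the merge $q_X$ is the only one attaining
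the largest rank not exceeding $\rk_{q_Y}(p)$. Given $\zeta$, these merges are
exchangeable, so this has probability at most $1/(s+1)$. Fix the $q_i$ so that it
happens to at most $N/s$ points in expectation. It now suffices to construct, for
each $q=q_i$, six links that cover all pairs $p\to p'$ with $\Gamma_p^q=1$.

By \eqref{eq:rank}, for such $p$ the relation $p\to p'$ holds exactly when
\[
  \rk_{q_X}(p)<c\le\rk_q(p)\qquad\text{or}\qquad\rk_q(p)<c\le\rk_{q_Y}(p).
\]
Each of these two conditions defines a bipartite graph on the two lanes. The
first depends only on $\xi$, and the second only on $\zeta$. In each graph, the
edges are the pairs $(a,b)$, with $a$ in one specified lane and $b$ in the other,
such that $a$ precedes $b$ in $q$ and follows it in a second merge. Below,
comparisons and intervals refer to $q$, and the letters $a$ and $b$ indicate the
lane.

\emph{Layers.}
Call an interval \emph{full} if every pair $a<b$ in it is an edge. Singletons are
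full, and so are subintervals of full intervals. If $(a,b)$ is an edge then
$[a,b]$ is full: for $a\le a'<b'\le b$, the second merge has $b'$ no later than
$b$, $b$ before $a$, and $a$ no later than $a'$. Cut $q$ greedily into
\emph{layers}, each the longest full prefix of what remains. A full interval
cannot contain a layer together with the next point. So each edge lies within a
layer or joins two consecutive layers.

Split the edges into three classes: those within a layer, those from an odd layer
to the next, and those from an even layer to the next. For each class, partition
$q$ into blocks $J$ that contain its edges, using single layers or the
corresponding pairs of layers. Let $B(p,p')=1/|J|$ on the edges of the class, and
$0$ elsewhere. Placing the rest of $P$ after $q$ as singleton blocks shows that
$B$ is a block operator. Then $A(p,p')=\Gamma_p^qB(p,p')$ satisfies (L1) and
(L2), and the six matrices so obtained cover the required pairs.

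For (L3), take two matching edges $(a,b)$ and $(a',b')$ in one block, with
$a<a'$. If they lie within a layer, then $(a,b')$ is an edge of the same class.
If they join two layers, then $a<a'<b$, so $(a',b)$ is one. Also $\Gamma^q=1$ on
$U$. A block with $\mu_J$ matching edges therefore has at least
$\mu_J+\binom{\mu_J}2\ge\mu_J^2/2$ positive entries in $U\times V$. Finally,
$\sum_J\mu_J^2/(2|J|)\ge|U|^2/(2|P|)$ by Cauchy--Schwarz. Summing over the pairs
$(j,j')$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:separate}]
By Mirsky's theorem, the active points can be partitioned into $L$ antichains.
Each has at most one point in each lane. Call one of them \emph{overfull} if its
$f$-sum is at least $1+\eps/2$. Summing $f(Q)-1$ over the antichains $Q$ gives
\[
  (f(P)-L)^+\le\eps|P|/2+W\cdot\#\{\text{overfull antichains}\}.
\]
So there are at least $\eps|P|/(2W)$ overfull antichains in expectation. Apply
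Lemma~\ref{lem:links} with $s=\lceil4W^2/\eps\rceil$, and discard the antichains
that contain an exceptional point. At least $\eps|P|/(4W)$ overfull ones remain
in expectation.

Sort each remaining overfull antichain by increasing $X$, breaking ties by
decreasing $Y$. It becomes a path $p_1\to\dots\to p_r$ with $2\le r\le W$. Its
\emph{type} consists of $r$, links $A_1,\dots,A_{r-1}$ with
$A_i(p_i,p_{i+1})>0$, and the numbers $\lambda_i$ obtained by rounding $f_{p_i}$
down to a multiple of $\eps/(4W)$. Note that $\sum_i\lambda_i\ge1+\eps/4$. The
number of types is bounded in terms of $W$ and $\eps$. Hence some fixed type is
taken by $a|P|$ antichains, where $a=a(\xi,\zeta)\in[0,1]$ satisfies
$\E a\ge\beta$ for some $\beta=\beta(W,\eps)>0$.

\emph{The witness.}
Let $V_i$ be the set of points $p$ in the $i$-th lane of this type with
$f_p\ge\lambda_i$. Give each tuple $(p_1,\dots,p_r)\in V_1\times\dots\times V_r$
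the weight $\prod_iA_i(p_i,p_{i+1})$. Let $Z$ be the total weight, and let
$\bar g_p$ be the weight of the tuples containing $p$. Along a tuple of positive
weight, $X$ is nondecreasing and $Y$ is nonincreasing. The tuple therefore has
$h$-sum at most $1$, while its $f$-sum is at least $1+\eps/4$. It follows that
\begin{equation}\label{eq:witness}
  \langle\bar g,f-h\rangle\ge\frac\eps4\cdot\frac{\E Z}{|P|}.
\end{equation}
With pointwise products, we have $\bar g=\sum_iF_iG_i$, where
\[
  F_1=\one_{V_1},\quad F_{i+1}=\one_{V_{i+1}}\cdot A_i^\top F_i,\qquad
  G_r=\one_{V_r},\quad G_i=\one_{V_i}\cdot A_iG_{i+1}.
\]
The summands are fields supported on different lanes, so $\bar g$ is a field. It
is obtained from $K$-step and $2$-step fields by $O(W)$ products, sums and block
operators. Each operation at most adds up the $\|\cdot\|_1$-errors of its
arguments. By repeated use of Lemma~\ref{lem:block}, for every $\delta>0$ the
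field $\bar g$ is within $\delta$ of a $K'$-step field, with $K'$ depending only
on $K$, $W$ and $\delta$.

\emph{The total weight.}
Fix $(\xi,\zeta)$ and let $a_i=a/2^{i-1}$. We claim that at least $a_i|P|$ of the
antichains of our type have $F_i\ge(a/2^W)^{i-1}$ at their $i$-th point. This
holds for $i=1$. Assume it for some $i<r$, and let $U$ be the set of $i$-th
points of these antichains. Suppose that $\mu$ of these antichains have
$\sum_{p\in U}A_i(p,p_{i+1})<a_i/4$. Their $i$-th edges form a matching, so (L3)
gives $\mu^2/(2|P|)\le\mu a_i/4$, that is, $\mu\le a_i|P|/2$. The other
antichains establish the claim for $i+1$, since $a_i/4\ge a/2^W$.

Consequently $Z=F_r(P)\ge(a/2^W)^W|P|$. By Jensen's inequality and
\eqref{eq:witness}, we get $\langle\bar g,f-h\rangle\ge2\kappa$ for
$\kappa=\frac\eps8(\beta/2^W)^W$. Any step field $g$ within $\kappa$ of $\bar g$
satisfies the lemma.
\end{proof}

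\subsection{The general case}

The next lemma replaces long strings that are close to one another by short
strings.

\begin{lemma}\label{lem:local}
Let $x=x(\xi)$ and $y=y(\zeta)$ always be within distance $R$ of a string $z$,
with $x$ always $t$-bounded, and let $\eta\in(0,1)$. There are numbers
$\alpha(\xi),\beta(\zeta)\in[0,R]$ and strings $\tilde x(\xi),\tilde y(\zeta)$ of
length at most $5R/\eta$, with $\tilde x$ always $t$-bounded, such that
\[
  \E\big|\alpha+\beta+\ed(\tilde x,\tilde y)-\ed(x,y)\big|\le112\,t\eta R .
\]
\end{lemma}

\begin{proof}
The \emph{locations} of $z$ are its $|z|$ positions and $|z|+1$ gaps, in their
alternating order. Fix an optimal alignment of $x$ and $z$. Place each matched
character of $x$ at the location of its partner. Place each unmatched one in the
gap just after the previous matched character, or in the first gap if there is
none. Let $\mu_x$ be the measure on locations that counts the unmatched
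characters of $x$ and of $z$; its mass is at most $R$. For an interval $I$ of
locations, let $x_I$ be the substring placed in $I$. By optimality,
$\ed(x_I,z_I)=\mu_x(I)$. Make the same definitions for $y$, and put
$\mu=\mu_x+\mu_y$. The triangle inequality gives
\begin{equation}\label{eq:triangle}
  |\mu_x(I)-\mu_y(I)|\le\ed(x_I,y_I)\le\mu(I).
\end{equation}

Let $\nu=\E\mu$. Call $I$ \emph{heavy} if $\nu(I)\ge\eta|I|$ and \emph{light}
otherwise, and let $H$ be the union of the heavy intervals. A thin subcover shows
that $|H|\le4R/\eta$. Let $\alpha$ and $\beta$ be the masses of $\mu_x$ and
$\mu_y$ outside $H$. Form $\tilde x$ by concatenating $x_J$ over the maximal
intervals $J$ of $H$, using a fresh copy of the alphabet for each $J$. Form
$\tilde y$ in the same way. Their lengths are at most $|H|+R\le5R/\eta$, and
\[
  \tilde\ed:=\alpha+\beta+\ed(\tilde x,\tilde y)
  =\alpha+\beta+\sum_J\ed(x_J,y_J)\ge\ed(x,y).
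\]

For the opposite bound, partition the locations into as many intervals $I$ as
possible subject to $\ed(x,y)=\sum_I\ed(x_I,y_I)$. Every heavy part lies in a
single $J$. Splitting each $J$ into heavy parts and singletons, and using
\eqref{eq:triangle}, we obtain
\begin{equation}\label{eq:loss}
  \tilde\ed-\ed(x,y)\le\sum_{I\text{ light}}\big(\mu(I)-\ed(x_I,y_I)\big)
  \le2\sum_{I\text{ light}}\min(\mu_x(I),\mu_y(I)).
\end{equation}

We claim that every part with $\mu(I)\ge1$ has $|I|\le7t\mu(I)$. Assume $|I|>1$,
and let $G$ be the set of positions of $z$ in $I$ that are matched to both $x$
and $y$. Fix an optimal alignment of $x_I$ and $y_I$. For $c,c'\in G$, set
$\psi(c)=c'$ if this alignment matches the character of $x$ at $c$ to the
character of $y$ at $c'$. The partial map $\psi$ is strictly increasing. It has
no fixed point, since we could split $I$ at such a point. So it decomposes $G$
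into paths. All positions on a path hold the same symbol of $x$, and hence a path
has at most $t$ positions. At the end of a path, the character of $x$ is either
unmatched or matched to a character of $y$ placed outside $G$. Each of these two
events occurs at most $\mu(I)$ times, so $|G|\le2t\mu(I)$. Thus
$|I|\le2(|G|+\mu(I))+1\le7t\mu(I)$.

Let $U_x$ be the union of all intervals $I$ with $\nu(I)\le14t\eta\,\mu_x(I)$,
and define $U_y$ similarly. A thin subcover gives
$\nu(U_x),\nu(U_y)\le28t\eta R$. By the claim, a light part with $\mu(I)\ge1$
lies in $U_x$ if $\mu_x(I)\ge\mu_y(I)$, and in $U_y$ otherwise. So
\eqref{eq:loss} is at most $2\mu_y(U_x)+2\mu_x(U_y)$. Since $U_x$ is independent
of $y$, we have $\E\mu_y(U_x)\le\E\nu(U_x)\le28t\eta R$. The other term is
symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ball}]
We may assume $R\ge1$. Let $\xi=i$ be uniform in $[M]$, let $\zeta=\sigma$, and
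let $y(\sigma)$ attain the maximum. Apply Lemma~\ref{lem:local}, and then apply
Lemma~\ref{lem:structure} to $\tilde x$ and $\tilde y$. With small enough
accuracies, depending only on $t$ and $\eta$, we get
\[
  \ed(x_i,y(\sigma))=\alpha'(i)+\beta'(\sigma)-2F(i,\sigma)+e(i,\sigma),
  \qquad\E|e|\le\eta R.
\]
Here $|\alpha'|,|\beta'|\le K_0R$, and $F$ is a sum of at most $K_0R$ functions
that are $K_0$-step, for some $K_0=K_0(t,\eta)$.

Multiply by $\sigma_i$, sum over $i$, and take the expected absolute value. The
term $e$ contributes at most $\eta RM$. For fixed $c\in[-1,1]^M$ we have
$\E|\sum_i\sigma_ic_i|\le\sqrt M$, so $\alpha'$ and $\beta'$ each contribute at
most $K_0R\sqrt M$. As $\sigma$ varies, a $K_0$-step function ranges over at most
$K_0$ fixed vectors $c$, so it contributes at most $K_0\sqrt M$. The bound
follows with $K=2K_0+2K_0^2$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:sample}.}
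Let $z$ be a median of $S$ and $D=\obj(S,z)$. The case $D=0$ is trivial. Put
$b=\obj(T,z)-D$, $\theta=\eps^2/20$ and $g_y(x)=\ed(x,y)-\ed(x,z)$. Then
$\mathrm{err}(y):=|\obj(T,y)-b-\obj(S,y)|$ is the absolute difference between the
averages of $g_y$ over $T$ and over $S$.

First consider the strings $y$ with $\ed(y,z)\le D/\theta$, for which
$|g_y|\le D/\theta$. Let $R=D/\theta^2$. Set $\bar x=x$ if $\ed(x,z)\le R$, and
$\bar x=z$ otherwise. At most a $\theta^2$ fraction of $S$ is changed, so
replacing each $x$ by $\bar x$ changes $\E\sup_y\mathrm{err}(y)$ by at most
$4\theta D$. After the replacement, symmetrization and
Proposition~\ref{prop:ball} bound this quantity by $4R(\eta+K/\sqrt M)$. That is
at most $8\theta D$ when $\eta=\theta^3$ and $M\ge K^2/\theta^6$. Recall also
that $\obj(S,y)\ge D$.

For the other strings $y$ we have $\obj(S,y)\ge D/\theta-D\ge D/(2\theta)$. Since
$|g_y(x)-\ed(y,z)|\le2\ed(x,z)$, we also have
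$\mathrm{err}(y)\le2(\obj(T,z)+D)$, which has expectation $4D$.

Altogether, $\E\sup_y\mathrm{err}(y)/\obj(S,y)\le12\theta+8\theta=\eps^2$, and
Markov's inequality completes the proof. \qed

\section{Approximate Median String in Near-Linear Time}\label{sec:scheme}

In this section we prove Theorem~\ref{thm:scheme}. The main task is to solve the
sampled instance $T=\{x_1,\dots,x_M\}$ quickly. Give a column $\gamma$ the weight
$2|\gamma|-M$, and call it a \emph{majority} column if its weight is positive. A
consistent sequence spells a string whose total distance to $T$ is at most
$\sum_i|x_i|$ minus the weight of the sequence. By Section~\ref{sec:prelim}, a
heaviest sequence makes this bound equal to $M\cdot\opt(T)$, and we may assume
that it has only majority columns.

\paragraph{Procedure \textsc{SparseColumns}$(T,C)$.}
\begin{enumerate}
\item Give each majority column $\beta$ an independent uniform rank
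  $\rho(\beta)\in(0,1]$.
\item For each majority column $\gamma$, let its \emph{menu} consist of the
  majority columns $\beta$ such that $0<\gamma_i-\beta_i\le C/\rho(\beta)$ for
  some $i$ in both supports.
\item Create a node $(\gamma,J,\pi)$, of weight $2|J|-M$, for each majority
  column $\gamma$, nonempty subset $J$ of its support, and vector
  $\pi\in\mathbb Z^M$ of the following form. For $j\in J$, $\pi_j=\gamma_j$. For
  $j\notin J$, $\pi_j$ is $0$ or is $\beta_j$ for some $\beta$ in the menu of
  $\gamma$.
\item Let $(\gamma,J,\pi)$ precede $(\gamma',J',\pi')$ if $\pi\le\pi'$
  coordinatewise, with strict inequality on $J'$. Find a heaviest (possibly
  empty) path, and return the string spelled by its nodes of positive weight.
\end{enumerate}
Along any path, the columns $\gamma$ restricted to $J$ form a consistent
sequence. For $t=1$, two majority columns of such a sequence cannot hold the same
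symbol, so the output is $1$-bounded.

\paragraph{Running time analysis.}
Treat $M$, $t$ and $C$ as constants. At most $(t+1)^M$ columns use a given
position, so there are $O(n)$ columns. The menus are built by scanning forward
from each $\beta$, in expected time $O(\log n)$ per column. The size of a menu is
a sum of independent indicators with mean $O(\log n)$, so its $M$-th moment is
$O(\log^Mn)$. There are thus $O(n\log^Mn)$ nodes in expectation, and never more
than $n^{O(1)}$. Process them by increasing $\sum_j\pi_j$. Finding the best
predecessor of a node is a maximum query over an orthant in $M$ dimensions, which
a range tree supports, with updates, in time $O(\log^Mn)$. The expected total
time is $O(n\log^{2M}n)$.

\begin{lemma}\label{lem:sparse}
For $C\ge2$, the output $\hat y$ satisfies
$\E\,\obj(T,\hat y)\le\big(1+\frac{2M}{C-1}\big)\opt(T)$.
\end{lemma}

\begin{proof}
Let $\gamma^1,\dots,\gamma^\ell$ be a heaviest consistent sequence of majority
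columns. Its cost $\Phi=M\cdot\opt(T)$ equals the number of unused input
positions plus $\sum_c(M-|\gamma^c|)$. Charge each unused position of $x_i$ to
the next column that uses $x_i$, if there is one. Let $\tau(c)$ be $c$ plus the
number of charges to the first $c$ columns. Any two columns $c<c'$ share a string
$i$, and for this string $0<\gamma^{c'}_i-\gamma^c_i\le\tau(c')-\tau(c)$.

For each $j\in[M]$ separately, scan the columns that use $x_j$ from right to
left. At column $c$, let $e$ be the most recently accepted index (initially
$\ell+1$), and define the \emph{span} $s=\tau(e-1)-\tau(c)$. \emph{Accept} $c$
for $j$ if $s\,\rho(\gamma^c)\le C$, and \emph{reject} it otherwise. If $c$ is
accepted, then $\gamma^c$ is in the menu of every $\gamma^{c'}$ with $c<c'<e$.

We can therefore form a path as follows. At column $c$, let $J$ be the set of $j$
for which $c$ was accepted, and skip the column if $J$ is empty. Let $\pi_j$ be
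the position in $x_j$ of the last column up to $c$ accepted for $j$, or $0$ if
there is none. Compared with the original sequence, this path loses weight at
most $2$ per rejection.

Let $r_j$ count the rejections for $j$. The span of a column is determined before
its rank is examined. Given the past, its rejection probability is at most
$\min(1,s/C)$, which is $s/C$ times its acceptance probability. So $C\,\E r_j$ is
at most the expected sum of the accepted spans. These spans cover disjoint ranges
of columns, none of which is accepted for $j$, so their sum is at most
$\Phi+r_j$. Hence $\E r_j\le\Phi/(C-1)$, and the expected loss is at most
$2M\Phi/(C-1)$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:scheme}.}
Let $\theta=\eps/4$, draw $T$ as in Theorem~\ref{thm:sample} with accuracy
$\theta$, and run the procedure with $C=1+2M/\theta^2$. Let $z$ be a median of
$S$. Since $\E\,\opt(T)\le\opt(S)$, Lemma~\ref{lem:sparse} and Markov's
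inequality give $\obj(T,\hat y)\le\opt(T)+\theta\,\opt(S)$ with probability at
least $1-\theta$. So with probability at least $1-2\theta$,
\[
  (1-\theta)\obj(S,\hat y)\le\obj(T,\hat y)-b
  \le\obj(T,z)-b+\theta\,\opt(S)\le(1+2\theta)\opt(S),
\]
and the ratio is at most $1+\eps$. For the deterministic algorithm, compute an
exact median of each of the $m^M$ possible samples and return the best for $S$.

For hardness we reduce from vertex cover. Given a graph on $[n]$ with edge set
$E\ne\emptyset$, let $H=|E|n$ and $z=1\,2\cdots n$. The input consists of $H$
empty strings, $H+|E|-1$ copies of $z$, and the two-symbol string $vu$ for each
edge with endpoints $u<v$. A subsequence $y$ of $z$ has total distance
\[
  (H+|E|-1)n+|y|+2\cdot\#\{\text{edges with no endpoint in }y\}.
\]
The minimum of this expression is $(H+|E|-1)n$ plus the vertex cover number. Any
other $y$ has $|y|+\ed(y,z)\ge n+2$, so its total distance is at least
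$H(n+2)>(H+|E|)n$, which is larger. \qed

\section{Medians That Must Be Permutations}\label{sec:perm}

In this section we prove Theorem~\ref{thm:perm}. Let $y^*$ be a best permutation
for $S$, with $D=\obj(S,y^*)$, and let $\theta\in(0,1)$. By Markov's inequality,
a uniform sample has $\obj(T,y^*)\le(1+\theta)D$ with probability at least
$\theta/2$. So some $T$ of size $M_0(1,\theta/3)$ satisfies both this bound and
Theorem~\ref{thm:sample} with accuracy $\theta/3$. An $\alpha$-approximate
permutation $\hat y$ for this $T$ has
\begin{align*}
  (1-\theta)\obj(S,\hat y)&\le\big(\obj(T,y^*)-b\big)+(\alpha-1)\obj(T,y^*)\\
  &\le\alpha(1+\theta)D .
\end{align*}
Trying all samples, with $\theta$ small enough, proves the reduction.

The value $\alpha=3/2$ for a fixed number $M$ of inputs is due to~\cite{CDK21}.
We include a short proof. Call $|\gamma|/M$ the \emph{share} of a column, and
give the column a weight equal to its share minus $1/3$. Compute a heaviest
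consistent sequence, with positive weights only. If $D'$ is the optimal average
Ulam distance, then an optimal permutation shows that the total weight $V$ is at
least $2n/3-D'$. The columns holding one symbol have disjoint supports, so there
are at most two. Keep the larger one, and append all missing symbols at the end.

The resulting permutation has average Ulam distance at most $\sum_a(1-k_a)$,
where $k_a$ is the share kept for symbol $a$ (zero if none). Let $V_a$ be the
original weight of the columns holding $a$. We claim that
$1-k_a\le\frac32(\frac23-V_a)$. This is an equality if $a$ had at most one
column. If it had two, with shares $k\ge k'$, the claim reads $k+3k'\le2$, which
holds because $k+k'\le1$. Summing over $a$ bounds the distance by
$\frac32(\frac23n-V)\le\frac32D'$. \qed

\section{Coresets for $k$-Median}\label{sec:coreset}

In this section we prove Theorem~\ref{thm:coreset}, by importance sampling as
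in~\cite{LS10}. Partition the input according to an optimal $k$-median solution.
Let $S$ now denote one cluster, with center $z$ and $D=\obj(S,z)$, and let
$\obj(S,C)$ be the average of $\ed(x,C)$ over $S$. If $D=0$, one point suffices.
Otherwise it is enough to estimate every $\obj(S,C)$ within
$\frac\eps2(D+\obj(S,C))$, because $\sum|S|D$ over the clusters is the optimal
cost.

Draw $x_1,\dots,x_M$ independently with probabilities proportional to
$\rho(x)=\ed(x,z)+D$, and use the unbiased estimator
$\frac{2D}M\sum_i\ed(x_i,C)/\rho(x_i)$. Let $\Psi$ be the class of functions
\[
  \psi_{\lambda,y}(x)=\min\big(1,\lambda\,\ed(x,y)/\rho(x)\big),
  \qquad\lambda\in[0,1],\ y\text{ a string}.
\]

\begin{claim}\label{clm:psi}
If $M$ is large enough in terms of $t$ and $\theta\in(0,1)$, then
$\Rad(\Psi)=O(\theta)$ on every sample.
\end{claim}

Assume the claim for now. For $\lambda=D/(D+\ed(z,C))$ we have
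$\lambda\ed(x,C)\le\rho(x)$, and so
$\lambda\ed(x,C)/\rho(x)=\min_{y\in C}\psi_{\lambda,y}(x)$. By contraction and
the identity $2\min(a,b)=a+b-|a-b|$, minima of $k$ functions from $\Psi$ have
Rademacher average $O(k\theta)$. This class contains $0$, so symmetrization,
applied to it and to its negative, gives a sample on which all its empirical
means are accurate within $O(k\theta)$. The error of the estimator is then
$O(k\theta)(D+\ed(z,C))$. Since $\ed(z,C)\le D+\obj(S,C)$, taking $\theta$ to be
a small multiple of $\eps/k$ proves the theorem.

\begin{proof}[Proof of Claim~\ref{clm:psi}]
Sort the sample by $\rho$. For integers $j$, let $s_j=\theta^{-j}$ and
$G_j=\{i:s_{j-1}\le\rho(x_i)<s_{j+2}\}$. Given $y$, let $r=\ed(y,z)$ and choose
$j$ with $s_j\le r<s_{j+1}$. This splits the sample into a prefix, the set $G_j$,
and a suffix. (If $r=0$, take the whole sample as the suffix.)

On the prefix, $\ed(x,z)\le\theta r$, so $\psi_{\lambda,y}$ is within $\theta$ of
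the nonincreasing function $\min(1,\lambda r/\rho)$. On the suffix,
$r\le\theta\rho$, so it is within $\theta$ of $\lambda\ed(x,z)/\rho(x)$. Up to an
error of $\theta M$, these two parts therefore contribute at most the largest
prefix sum of $\sigma_i$ plus the largest suffix sum of
$\sigma_i\ed(x_i,z)/\rho(x_i)$, with empty sums allowed. Both have expectation at
most $2\sqrt M$ by Doob's inequality.

A set $G_j$ of size at most $\theta M$ contributes at most $\theta M$. At most
$3/\theta$ of the sets are larger. For each of them, contraction and
Proposition~\ref{prop:ball}, with $R=s_{j+2}$, give
\[
  \E\sup_{\lambda,\ \ed(y,z)\le R}\ \sum_{i\in G_j}\sigma_i\psi_{\lambda,y}(x_i)
  \le\frac{R\,(\eta M+K\sqrt M)}{s_{j-1}}=\theta^{-3}(\eta M+K\sqrt M).
\]
These suprema are nonnegative, so their maximum is at most their sum. With
$\eta=\theta^5$ and $M$ large enough, the total is $O(\theta M)$.
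\end{proof}

\end{document}
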